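\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[all]{xy}
\usepackage[margin=1.1in]{geometry}
\usepackage[colorlinks=true]{hyperref}

\newtheorem{theorem}{Theorem}[subsection]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{example}[theorem]{Example}
\newtheorem{remark}[theorem]{Remark}
\makeatletter
\let\c@equation\c@theorem
\makeatother
\renewcommand{\theequation}{\thetheorem}

\newcommand{\Mbar}{\overline{\mathcal M}}
\newcommand{\cA}{\mathcal A}\newcommand{\cB}{\mathcal B}
\newcommand{\cG}{\mathcal G}\newcommand{\cO}{\mathcal O}
\newcommand{\cR}{\mathcal R}\newcommand{\cW}{\mathcal W}
\newcommand{\cZ}{\mathcal Z}
\newcommand{\fB}{\mathfrak B}\newcommand{\fD}{\mathfrak D}
\newcommand{\fM}{\mathfrak M}\newcommand{\fP}{\mathfrak P}
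\newcommand{\fQ}{\mathfrak Q}\newcommand{\fS}{\mathfrak S}
\newcommand{\fW}{\mathfrak W}
\newcommand{\CC}{\mathbb C}\newcommand{\QQ}{\mathbb Q}
\newcommand{\RR}{\mathbb R}\newcommand{\ZZ}{\mathbb Z}
\newcommand{\NN}{\mathbb N}\newcommand{\PP}{\mathbb P}
\newcommand{\Gm}{\mathbb G_m}\newcommand{\bT}{\mathbf T}
\newcommand{\uX}{\underline X}\newcommand{\uA}{\underline{\mathcal A}}
\newcommand{\Log}{\operatorname{Log}}\newcommand{\Aut}{\operatorname{Aut}}
\newcommand{\DR}{\operatorname{DR}}\newcommand{\Div}{\operatorname{Div}}
\newcommand{\vir}{\mathrm{vir}}\newcommand{\gr}{\mathrm{gr}}
\newcommand{\fix}{\mathrm{fix}}\newcommand{\mov}{\mathrm{mov}}

\begin{document}

\title{Virtual localization for stable logarithmic maps}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove a torus localization formula for the virtual class of the space of stable logarithmic maps to any projective, logarithmically smooth target. However singular the logarithmic structure of the moduli space may be, the formula acquires at most two new denominators, given by the times at which a tropical flow leaves a cone. For a large class of normal crossings pairs, including all toric ones, we evaluate it as a sum over the fixed loci of ordinary stable maps. Each term is a logarithmic double ramification cycle multiplied by the canonical form of a polyhedron. This extends the relative localization formula of Graber and Vakil from one divisor to any number.
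\end{abstract}

\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}

Throughout, the ground field is $\CC$, logarithmic structures are fine and saturated, and Chow groups have rational coefficients. We write $\Log$ for Olsson's stack of logarithmic structures \cite{Olsson}.

\subsection{Statement of results}\label{sec:statement}

Let $X$ be a projective, logarithmically smooth scheme. The stack $\Mbar_\Gamma(X)$ of stable logarithmic maps was constructed in \cite{GS,Chen,AC,Wise}, and Abramovich, Chen, Marcus and Wise \cite{ACMW} proved that it is proper without any restriction on the logarithmic structure. When a torus acts on $X$, one would like to compute the resulting invariants by localization. The formula of Graber and Pandharipande \cite{GP} does not apply, because the obstruction theory is relative to $\Log$, which has arbitrary toric singularities. Our aim is to supply a formula that does.

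Let $T=\Gm$, with equivariant parameter $t$. Let $Y$ be a separated logarithmic Deligne--Mumford stack of finite type, with an action of $T$ and an equivariant perfect obstruction theory over $\Log$. For a connected component $F$ of the fixed locus, let $N_F$ be the moving part of the virtual tangent complex of $Y$ over $\Log$. We assume that $N_F$ has a global resolution by vector bundles. All of this holds for $Y=\Mbar_\Gamma(X)$.

At a point of $F$, let $\sigma$ be the cone dual to the characteristic monoid. For stable logarithmic maps, $\sigma$ is the cone of tropical maps of a given type. The weights of $T$ on the logarithmic structure define a vector $\xi$ in the span of $\sigma$, and we define the \emph{exit times}
\begin{equation}\label{eq:exit}
\tau_+(n)=\sup\{\theta: n-\theta\xi\in\sigma\},\qquad
\tau_-(n)=\sup\{\theta: n+\theta\xi\in\sigma\}\qquad(n\in\sigma).
\end{equation}
Each is either piecewise linear or identically infinite. \emph{When one is infinite, every factor and every divisor carrying its sign is omitted, here and throughout.} In Section~\ref{sec:rubber} we construct a projective morphism $R_F\to F$, the \emph{rubber space} of $F$. It has a virtual class, and $\tau_\pm$ define divisor classes on it.

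\begin{theorem}\label{thm:main}
Let $\iota_F\colon R_F\to Y$ be the projection. In $A_*^T(Y)[t^{-1}]$ we have
\[
[Y]^\vir=\sum_F(\iota_F)_*\,\frac{[R_F]^\vir}{e(N_F)\,(t+\tau_+)\,(-t+\tau_-)}.
\]
\end{theorem}

No resolution of singularities or other choice enters the statement. A torus of higher rank is treated by restricting to general one-parameter subgroups.

Our second theorem evaluates these contributions in terms of ordinary stable maps. Let $\uX$ be smooth and projective, and let $X$ carry the logarithmic structure of a simple normal crossings divisor $D=D_1+\dots+D_k$. Suppose that a torus $\bT$ acts on $\uX$, preserves each $D_j$, and satisfies the following condition.
\begin{itemize}
\item[$(\star)$] If the orbit of a point $x\in D_j$ has dimension at most one, then the identity component of its stabilizer acts nontrivially on the normal line to $D_j$ at $x$.
\end{itemize}
The condition holds whenever $\uX$ has finitely many orbits of dimension at most one, for instance for a toric variety with any part of its boundary. It holds for toric bundles over any smooth projective base, with any part of the fiberwise boundary. It also holds when $\Gm$ acts nontrivially and fixes $D$ pointwise.

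Fix $\Gamma=(g,n,\beta,c)$, where $c_i\in\NN^k$ is the contact order of the $i$-th marking. Assume $n\ge1$, as can be arranged by adding a marking of contact order zero. Let $\epsilon\colon\Mbar_\Gamma(X)\to\Mbar_{g,n}(\uX,\beta)$ forget the logarithmic structure.

\begin{theorem}\label{thm:snc}
Under $(\star)$, we have in localized $\bT$-equivariant Chow groups
\[
\epsilon_*[\Mbar_\Gamma(X)]^\vir=\sum_{G,\,u}\frac1{|\Aut G|}\,(\iota_{G,u})_*\,\frac{\cZ_{G,u}\cap[\DR_{G,u}]^\vir}{e(N_G)}.
\]
Here $G$ runs over the graphs of fixed ordinary stable maps, and $u$ over the slopes on $G$. The space $\DR_{G,u}$ is a logarithmic double ramification space, and $\cZ_{G,u}$ is the explicit function \eqref{eq:Z}. Only finitely many terms are nonzero.
\end{theorem}

The terms are defined in Sections~\ref{sec:graphs} and~\ref{sec:factor}. Each is the contribution of a part of the logarithmic fixed locus, so one may also insert classes from the strata of $D$ to which the markings evaluate. For toric pairs, the theorem reduces all equivariant invariants, in every genus and for all contact orders, to tautological integrals over moduli spaces of curves (Section~\ref{sec:GKM}).

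For a smooth divisor fixed pointwise, a localization formula was proved by Graber and Vakil \cite{GV} for relative stable maps, and by Molcho and Routis \cite{MoR} for Kim's logarithmic maps to expansions. Ranganathan and Urundolil Kumaran \cite{RUK} point out the lack of a general logarithmic formula, and report progress by Graber, which we have not seen in print. Recently Graber, Hu and Zaslow \cite{GHZ} applied localization to stable logarithmic maps, computing the local classes by toric methods in examples. The existence of \emph{some} class on the fixed locus with the right pushforward follows from general results \cite{EG,Kresch}. What is new here is the determination of that class.

\begin{remark}
Theorem~\ref{thm:main} uses nothing about curves, so it applies equally to other logarithmic virtual classes, such as those of \cite{MRDT}. Theorem~\ref{thm:snc} does use $(\star)$. For other actions Theorem~\ref{thm:main} remains valid, but we do not express its terms through ordinary stable maps.
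\end{remark}

\subsection{Method}

One can resolve the singularities of $\Log$, apply \cite{GP}, and push forward, in the spirit of \cite{AW,ACMW}. The resulting sum depends on the resolution, and its terms have no evident meaning. We make instead the coarsest subdivision on which the exit times are linear. It is usually still singular. However, the fixed locus of the flow becomes the intersection of just two divisors, whose weights are $t$ and $-t$. We intersect the virtual class with these divisors, localize, and divide by their classes.

For Theorem~\ref{thm:snc} we cut the curve at the nodes on which the torus acts nontrivially. The logarithmic gluing conditions at those nodes are replaced by piecewise linear divisor classes. What remains is a pushforward along a toric morphism, which Brion's formula computes. The following subsections set out these steps.

\subsection{The exit divisors}

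The exit times are defined only along $F$, and their extensions to nearby strata can be multivalued. We therefore work on an \'etale neighborhood of $F$.

\begin{proposition}\label{prop:exit}
There is an equivariant, representable, \'etale morphism $U\to Y$ of finite type with $U^T=U\times_YY^T=F$. There are also an equivariant projective morphism $p\colon\widetilde U\to U$, a virtual class $[\widetilde U]^\vir$, and equivariant $\QQ$-line bundles $E_\pm$ on $\widetilde U$, such that:
\begin{enumerate}
\item $p_*[\widetilde U]^\vir=[U]^\vir$;
\item $R_F$ is a closed substack of $\widetilde U$ with the same support as $\widetilde U^T$, and $c_1^T(E_\pm)$ restricts on it to $\pm t+\tau_\pm$;
\item $c_1^T(E_+)\,c_1^T(E_-)\cap[\widetilde U]^\vir$ is the pushforward of $[R_F]^\vir/e(N_F)$.
\end{enumerate}
\end{proposition}

The proof is in Section~\ref{sec:proofexit}.

\subsection{Graphs and slopes}\label{sec:graphs}

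Let $f\colon C\to\uX$ be a $\bT$-fixed stable map. Call a node \emph{moving} if its smoothing parameter has nonzero weight. Normalizing the moving nodes cuts $C$ into connected \emph{pieces} $C_v$. The \emph{graph} $G$ of $f$ has a vertex for each piece, an edge for each moving node, and a leg for each marking. A \emph{flag} is a half-edge or a leg, and we identify it with a point of a piece.

The graph is decorated by the genus and curve class of each piece. It also records, for each flag $h$, the component of $\uX^\bT$ containing $f(h)$ and the weight $\omega_h$ of the tangent line $T_h$. The set
\[
I_v=\{j: f(C_v)\subset D_j\}
\]
is determined by $G$ (Lemma~\ref{lem:pieces}). Let $\Mbar_G$ be the stack of fixed stable maps together with an identification of their graph with $G$. It carries the virtual class of \cite{GP}. With $\pi$ the projection from the universal curve, put
\[
N_G=\bigl(R\pi_*f^*T_X^{\log}-R\pi_*T_C^{\log}\bigr)^\mov,\qquad T_C^{\log}=\omega_\pi(p_1+\dots+p_n)^\vee .
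\]

A system of \emph{slopes} $u$ assigns to each flag a vector $u_h\in\ZZ^k$ such that:
\begin{enumerate}
\item $u_h=c_i$ on the $i$-th leg, and $u_h+u_{h'}=0$ on each edge $\{h,h'\}$;
\item the sum of $u_{h,j}$ over the flags of $v$ is the degree of $f^*\cO(D_j)$ on $C_v$;
\item if $h$ lies on $C_v$ and $j\notin I_v$, then $u_{h,j}$ is the multiplicity of $f^*D_j$ at $h$.
\end{enumerate}

The space $\DR_{G,u}$ parameterizes a point of $\Mbar_G$ together with, for every $v$ and every $j\in I_v$, a piecewise linear function $\alpha_{v,j}$ on the tropicalization of $C_v$. This function has slope $u_{h,j}$ along each flag and minimum value zero, and $\cO(\alpha_{v,j})$ is required to be fiberwise isomorphic to $f^*\cO(D_j)|_{C_v}$. Up to subdivision, this is the double ramification space of \cite{Holmes,MW}; see \cite{JPPZ,BHPSS} for versions with a target. Its virtual class is recalled in Section~\ref{sec:DR}. We write $\iota_{G,u}$ for its map to $\Mbar_{g,n}(\uX,\beta)$, and $a_{h,j}$ for the value of $\alpha_{v,j}$ at the vertex carrying $h$.

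\subsection{The tropical factor}\label{sec:factor}

Introduce a variable $\ell_e$ for each edge, and a variable $\delta_{v,j}$ for each pair with $j\in I_v$. Call them collectively $z=(z_\gamma)_{\gamma\in J}$. For $j\notin I_v$, set $\delta_{v,j}=a_{h,j}=0$. Orient each edge $e$ arbitrarily, say from a flag $h$ on $v$ to a flag $h'$ on $v'$. Let $K$ be the set of pairs $(e,j)$ with $j\in I_v\cup I_{v'}$, and for these put
\begin{equation}\label{eq:x}
x_{e,j}=(\delta_{v',j}+a_{h',j})-(\delta_{v,j}+a_{h,j})-u_{h,j}\,\ell_e .
\end{equation}
The equations $x_{e,j}=0$ say that the functions $\delta_{v,j}+\alpha_{v,j}$ glue to a tropical map.

Let $Q(a)$ be the polyhedron in $\RR^J$ on which all $z_\gamma$ and all $x_{e,j}$ are nonnegative. Let $\Omega_{Q(a)}$ be its canonical form, a rational function of $z$ recalled in Section~\ref{sec:forms}. Define
\begin{equation}\label{eq:Z}
\cZ_{G,u}=\Omega_{Q(a)}(z)\prod_{(e,j)\in K}x_{e,j}.
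\end{equation}
By Proposition~\ref{prop:push}, $\cZ_{G,u}\prod_\gamma z_\gamma$ is a polynomial in $z$ whose coefficients are continuous piecewise polynomials in $a$. These coefficients act on the virtual class of a sufficiently fine subdivision of $\DR_{G,u}$. For the remaining variables we substitute
\begin{equation}\label{eq:subst}
\ell_e\mapsto c_1^\bT(T_h\otimes T_{h'}),\qquad
\delta_{v,j}\mapsto c_1^\bT\bigl(f^*\cO(D_j)|_h\otimes T_h^{-u_{h,j}}\bigr)-a_{h,j},
\end{equation}
where in the second formula $h$ is any flag of $v$. All these classes have nonzero weight, so they are invertible. For $D=\emptyset$ one gets $\cZ_{G,u}=\prod_e\ell_e^{-1}$, the node factors of \cite{GP}.

Let $\Mbar_{G,u}$ be the stack of fixed stable logarithmic maps whose underlying graph is identified with $G$ and whose slopes are $u$. It is finite \'etale over an open and closed part of the fixed locus.

\begin{proposition}\label{prop:contribution}
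Let $\zeta$ be the localized class on $\Mbar_\Gamma(X)^\bT$ whose pushforward is $[\Mbar_\Gamma(X)]^\vir$. The pullback of $\zeta$ to $\Mbar_{G,u}$ has the same pushforward to $\Mbar_G$ as the class
$\cZ_{G,u}\cap[\DR_{G,u}]^\vir/e(N_G)$.
\end{proposition}

The proof occupies Section~\ref{sec:snc}. The two theorems now follow.

\begin{proof}[Proof of Theorem~\ref{thm:main}]
By Theorem~\ref{thm:GP}(1), $[Y]^\vir$ is the pushforward of a sum of classes $\zeta_F$ on the fixed components. Pulling back to $U$ shows that $\zeta_F$ is the unique class on $F$ with pushforward $[U]^\vir$. By Theorem~\ref{thm:GP}(1) for $\widetilde U$ and Proposition~\ref{prop:exit}(2), the classes $c_1^T(E_\pm)$ act invertibly on $A_*^T(\widetilde U)[t^{-1}]$. Divide the identity of Proposition~\ref{prop:exit}(3) by them and apply $p_*$. This identifies $\zeta_F$ with the stated class.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:snc}]
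The fixed locus of $\Mbar_\Gamma(X)$ is the disjoint union over $G$ of the quotients of $\coprod_u\Mbar_{G,u}$ by $\Aut G$. Since $\Mbar_\Gamma(X)$ is of finite type, almost all $\Mbar_{G,u}$ are empty. Now sum Proposition~\ref{prop:contribution} over $G$ and $u$.
\end{proof}

\section{The stack $\Mbar_\Gamma(X)$ and its fixed locus}

\subsection{Fixed loci and graded points}

We use Kresch's Chow groups \cite{Kresch}, and specify a perfect obstruction theory by its virtual tangent complex. A morphism $q$ with such a theory has a virtual pullback $q^!$. It commutes with projective pushforward, flat pullback and Gysin maps, and it is functorial for compatible triples \cite{Manolache}.

Suppose $T$ acts on a Deligne--Mumford stack $Y$ of finite type. We replace $T$ by a finite cover whenever needed. The fixed locus is then the closed substack $Y^T$ of sections of $[Y/T]\to BT$; see \cite{AKLPR}.

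For a quasi-separated algebraic stack $\fB$, locally of finite type and with affine stabilizers, the stack of \emph{graded points} $\fB^\gr=\operatorname{Hom}(BT,\fB)$ is algebraic \cite{AHR,HL}. An invariant morphism $Y\to\fB$ induces $Y^T\to\fB^\gr$. For any $\fB'\to\fB$, the definitions give
\begin{equation}\label{eq:basechange}
(Y\times_\fB\fB')^T=Y^T\times_{\fB^\gr}\fB'^{\,\gr}.
\end{equation}

\begin{lemma}\label{lem:fixed}
If $\mathbb E$ is an equivariant perfect obstruction theory for $Y\to\fB$, then $(\mathbb E|_{Y^T})^\fix$ is one for $Y^T\to\fB^\gr$. This construction respects base change and compatible triples. The functor $\fB\mapsto\fB^\gr$ preserves smooth morphisms and \'etale morphisms.
\end{lemma}

\begin{proof}
Let $S\subset S'$ be a square-zero extension of affine schemes. A lifting problem for $Y^T\to\fB^\gr$ along $S\subset S'$ is a lifting problem for $[Y/T]\to\fB\times BT$ along $S\times BT\subset S'\times BT$. Cohomology on $S\times BT$ is the invariant part of cohomology on $S$. Hence the lifting criterion of \cite[Theorem~4.5]{BF} passes from $\mathbb E$ to its fixed part. The same argument applies to the lifting criteria for smooth and \'etale morphisms. The compatibilities hold because taking fixed parts is exact.
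\end{proof}

We use the following results of Kresch \cite{Kresch} and of Graber and Pandharipande \cite{GP}, the latter in the form proved in \cite{CKL}.

\begin{theorem}\label{thm:GP}
Let $T$ act on a Deligne--Mumford stack $Y$ of finite type.
\begin{enumerate}
\item The pushforward $A_*(Y^T)[t^{\pm1}]\to A_*^T(Y)[t^{-1}]$ is bijective.
\item Suppose $Y$ has an equivariant perfect obstruction theory over a smooth stack $\fB$. Let $N$ be the moving part of the associated absolute theory, and assume that $N$ has a global resolution. Then $[Y]^\vir$ is the pushforward of $[Y^T]^\vir/e(N)$, where $[Y^T]^\vir$ is the virtual pullback of $[\fB^\gr]$.
\end{enumerate}
\end{theorem}

Part (1) also holds for tori of higher rank \cite{AKLPR}.

\subsection{Artin fans}

For a cone $\sigma$, let $V_\sigma$ be the affine toric variety, $T_\sigma$ its torus, and $\cA_\sigma=[V_\sigma/T_\sigma]$. Put $\cA=[\mathbb A^1/\Gm]$. The $\cA_\sigma$ form a representable \'etale cover of $\Log$ \cite{Olsson}.

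A section $m$ of the characteristic sheaf gives a line bundle $\cO(m)$ with a section. We normalize so that a boundary divisor $D$ gives $\cO(D)$, and we also write $m$ for $c_1(\cO(m))$. In this way piecewise linear and piecewise polynomial functions act on the Chow groups of subdivisions.

We will need the subdivision theorem of \cite[Section~4]{ACMW}. It says that every quasi-compact Artin fan has a smooth projective subdivision with a strict map to some $\cA^m$, whose coordinates correspond to the rays.

\subsection{Stable logarithmic maps}\label{sec:maps}

Let $\fM$ be the stack of prestable curves of genus $g$ with $n$ markings. The stack $\Mbar_\Gamma(X)$ has the perfect obstruction theory $R\pi_*f^*T_X^{\log}$ over the stack of logarithmic schemes over $\fM$ \cite{GS,AW}. That stack is smooth over $\Log$. We obtain an obstruction theory over $\Log$, with the same virtual class and with tangent class $R\pi_*f^*T_X^{\log}-R\pi_*T_C^{\log}$.

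These constructions apply to the family $[X/T]\to BT$, so they are equivariant. The map $\epsilon$ to the space of ordinary stable maps is finite \cite{ACMW,Wise2}. Thus $\Mbar_\Gamma(X)$ and its closed substacks have the resolution property, and Theorem~\ref{thm:main} applies.

In the normal crossings case there is a cartesian diagram
\begin{equation}\label{eq:square}
\vcenter{\xymatrix{
\Mbar_\Gamma(X)\ar[r]^-\epsilon\ar[d]&\Mbar_{g,n}(\uX,\beta)\ar[d]\\
\fM(\cA^k)\ar[r]&\fM(\uA^k).}}
\end{equation}
Here $\fM(\uA^k)$ parameterizes curves with $k$ line bundles, each with a section. The stack $\fM(\cA^k)$ parameterizes logarithmic curves with $k$ nonnegative piecewise linear functions $\phi_j$, with slopes $c_i$ on the legs. It is logarithmically \'etale over $\fM$ \cite{AW}. The bottom arrow sends $\phi_j$ to $\cO(\phi_j)$ with its section. The map $\uX\to\uA^k$ is smooth with tangent bundle $T_X^{\log}$, so both vertical arrows have obstruction theory $R\pi_*f^*T^{\log}_X$.

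\section{Exit times}

\subsection{The flow on a cone}

Let $P$ be a sharp monoid with dual cone $\sigma$, and let $\xi\colon P\to\ZZ$ be a homomorphism. It defines an action of $T$ on $V_\sigma$. The fixed scheme $V_\sigma^\xi$ is cut out by the monomials of nonzero weight. If $m_1,\dots,m_r$ generate $P$ up to saturation, then \eqref{eq:exit} reads
\begin{equation}\label{eq:min}
\tau_\pm=\min\bigl\{\,m_i/|\xi(m_i)|\ :\ \pm\xi(m_i)>0\,\bigr\}.
\end{equation}
Let $\widetilde V_\sigma\to V_\sigma$ be the projective subdivision into the common domains of linearity of $\tau_+$ and $\tau_-$. Let $E_\pm$ be the effective $\QQ$-Cartier divisors that these functions define on it.

\begin{lemma}\label{lem:cone}
\begin{enumerate}
\item The fixed locus of $\xi$ in $\widetilde V_\sigma$ is $E_+\cap E_-$, as a set.
\item The divisors $E_+$ and $E_-$ have no common component.
\item At each fixed point, $\cO(E_\pm)$ has weight $\pm1$.
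\item If $\xi$ lies in the span of a face $\sigma'\subset\sigma$, then the exit times of $\sigma$ restrict to those of $\sigma'$. An exit time is finite on $\sigma$ if and only if it is finite on $\sigma'$.
\end{enumerate}
\end{lemma}

\begin{proof}
Let $\rho$ be a cone of the subdivision, and let $n$ lie in its relative interior. The orbit of $\rho$ is pointwise fixed if $\xi$ is in the span of $\rho$, and has no fixed point otherwise. It lies in $E_+\cap E_-$ exactly when $\tau_\pm(n)>0$.

If $\xi$ is in the span of $\rho$, then $n+\theta\xi\in\rho$ for small $|\theta|$, so $\tau_\pm(n)>0$. Conversely, suppose $\tau_\pm(n)>0$. Then only generators of weight zero vanish at $n$. Translation by $\theta\xi$ changes all terms of each minimum in \eqref{eq:min} by the same amount. For small $|\theta|$ it therefore changes neither the set of vanishing generators nor the sets attaining the minima. Thus $n+\theta\xi\in\rho$, which proves (1).

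If both exit times are finite, then neither $\xi$ nor $-\xi$ lies in $\sigma$. No ray then has $\xi$ in its span, so (2) follows from (1). Part (3) is read off from \eqref{eq:min}. Part (4) holds because $\sigma'$ is the intersection of $\sigma$ with the span of $\sigma'$, and because the generators vanishing on $\sigma'$ have weight zero.
\end{proof}

\subsection{The rubber space}\label{sec:rubber}

The stack $\cA_\sigma^\gr$ is the disjoint union over $\xi$ of the stacks $[V_\sigma^\xi/T_\sigma]$. These form an \'etale cover of $\Log^\gr$, by Lemma~\ref{lem:fixed} and because $T$ is connected. Concretely, a graded point of $\Log$ is a logarithmic structure together with weights $\xi(m)$ on the line bundles $\cO(m)$, such that the section of $\cO(m)$ vanishes whenever $\xi(m)\ne0$.

Consider the \'etale sheaf on $\Log$ whose stalk at a point with cone $\sigma$ is the set of ordered pairs of functions on $\sigma$ of the following kind. Each function is the minimum of a finite, possibly empty, set of nonnegative rational linear forms. Generization maps are given by restriction to faces.

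Let $\cG\to\Log$ be the espace \'etal\'e of this sheaf. It is an Artin fan, with one chart $\cA_\sigma$ for each such pair. The tautological pair defines a subdivision $\widetilde\cG\to\cG$ with divisors $E_\pm$. Let $\cR_0$ be $E_+\cap E_-$ with its reduced structure.

By Lemma~\ref{lem:cone}(4), the exit times lift the map $\Log^\gr\to\Log$ to $\cG$. In charts, the lift is the closed embedding $[V_\sigma^\xi/T_\sigma]\subset\cA_\sigma$. Put
\[
\cR=\cR_0\times_\cG\Log^\gr .
\]
By Lemma~\ref{lem:cone}(1), the map $\cR\to\cR_0$ is \'etale. By Lemma~\ref{lem:cone}(2), the intersection product $E_+\cdot E_-$ pulls back to a well-defined cycle $[\cR]$ on $\cR$.

\begin{definition}
Let $q_F\colon F\to\Log^\gr$ be the induced map, with the obstruction theory of Lemma~\ref{lem:fixed}. We set
\[
R_F=F\times_{\Log^\gr}\cR,\qquad [R_F]^\vir=q_F^![\cR].
\]
The classes $\tau_\pm$ on $R_F$ are the nonequivariant first Chern classes of $\cO(E_\pm)$.
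\end{definition}

The name refers to the fact that the strata of $\cR$ correspond to families of flow lines of $\xi$ in $\sigma$. For stable logarithmic maps, these are tropical maps taken up to the flow. In that case the $m_i$ in \eqref{eq:min} may be taken to be the edge lengths, together with the functions measuring the distances from the vertices to the walls of their cones in the target.

\begin{example}
Let $P=\NN^r$ and $\xi=(1,\dots,1)$. Then $\tau_-$ is infinite, and $R_F\to F$ is a $\PP^{r-1}$-bundle. The class $1/(t+\tau_+)$ pushes forward to $\prod_i(t+m_i)^{-1}$, in agreement with \cite{GP}.

Now let $P$ be given by $m_1+m_2=m_3+m_4$, with weights $(1,-1,0,0)$. Then $\tau_+=m_1$ and $\tau_-=m_2$, and $[\cR]$ is the sum of the two components of the fixed scheme.
\end{example}

\subsection{Proof of Proposition~\ref{prop:exit}}\label{sec:proofexit}

Shrink $\cG$ to the union of the images of the charts at the points of $F$. It is then quasi-compact. The projection $Y\times_{\Log}\cG\to Y$ is \'etale, representable and equivariant. The composite $F\to\Log^\gr\to\cG$ gives a section of it over $F$, whose image is open in $Y^T\times_{\Log}\cG$. The remaining points of $Y^T\times_{\Log}\cG$ form a closed invariant subset. Remove them, and call the result $U$. This stack need not be separated, which Theorem~\ref{thm:GP} permits.

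The map $q\colon U\to\cG$ inherits the obstruction theory of $Y$, and $[U]^\vir=q^![\cG]$. Put
\[
\widetilde U=U\times_\cG\widetilde\cG,\qquad[\widetilde U]^\vir=q^![\widetilde\cG].
\]
Assertion (1) holds because $\widetilde\cG\to\cG$ is projective and birational.

The fiber of $p$ over a point of $F$ is the fiber of $\widetilde V_\sigma$ over the closed point of $V_\sigma$, with $T$ acting through $\xi$. Assertion (2) therefore follows from Lemma~\ref{lem:cone}(1) and (3).

The left side of (3) is the pushforward of $q^!(E_+\cdot E_-)$. Choose projective resolutions $\cR_i$ of the components of $\cR_0$. Write $E_+\cdot E_-$ as the pushforward of $\sum_ir_i[\cR_i]$, with $r_i\in\QQ$. The stack $Y_i=U\times_\cG\cR_i$ has an equivariant perfect obstruction theory over the smooth stack $\cR_i$, so Theorem~\ref{thm:GP}(2) applies to it.

Over a chart $\cA_\sigma$ at a point of $F$, we have $\cR_i=[V_i/T_\sigma]$ with $V_i$ smooth. The subgroup $\xi$ acts trivially on a dense open subset of $V_i$, by Lemma~\ref{lem:cone}(1), and hence on all of $V_i$. This has two consequences. First, \eqref{eq:basechange} gives $Y_i^T=F\times_\cG\cR_i$. Second, the tangent complex of $\cR_i$ has weight zero along $Y_i^T$, so the virtual normal bundle of $Y_i^T$ is the pullback of $N_F$.

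It follows that $q^![\cR_i]$ is the pushforward of
\[
q_F^![\cR_i\times_\cG\Log^\gr]\,/\,e(N_F).
\]
Multiplying by $r_i$, summing, and pushing forward to $\widetilde U$ gives (3). \qed

\section{Canonical forms}

\subsection{Cones and polyhedra}\label{sec:forms}

For a full-dimensional, strictly convex rational cone $\rho$, the integral
\[
\Omega_\rho(n)=\int_{\rho^\vee}e^{-\langle m,n\rangle}\,dm
\]
is a rational function of $n$. If $\rho$ is simplicial with facet equations $m_i$, then $\Omega_\rho=|\det(m_i)|/\prod_i m_i$.

This function is the equivariant multiplicity of $V_\rho$ at its fixed point \cite{Brion}. In particular it is additive under subdivision. Moreover, let $h$ be a polynomial in piecewise linear functions on a subdivision of a smooth cone with coordinates $m_1,\dots,m_r$. Then the pushforward of $h$ to $\cA^r$ is the polynomial
\begin{equation}\label{eq:brion}
m_1\cdots m_r\sum_\rho h_\rho\,\Omega_\rho,
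\end{equation}
where $\rho$ runs over the maximal cones.

For a full-dimensional polyhedron $Q$ containing no line, put
\[
\Omega_Q(z)=\sum_{v\text{ vertex of }Q}\Omega_{\operatorname{Cone}(Q-v)}(z-v).
\]
This is the canonical form of $Q$ in the terminology of \cite{ABL}. For cones and polyhedra that are empty or of smaller dimension, we set $\Omega=0$.

Let $A\colon\RR^J\to\RR^K$ be an integer matrix with no zero row, and let $b\in\RR^K$. Put $x=Az+b$ and
\[
Q_b=\{z\ge0,\ x\ge0\},\qquad \cZ_A(b;z)=\Omega_{Q_b}(z)\prod_{\kappa\in K}x_\kappa .
\]
The function \eqref{eq:Z} has this form, with $b_{e,j}=a_{h',j}-a_{h,j}$.

The minors of $(A\,|\,b)$ that involve the last column define a hyperplane arrangement in $\RR^K$. We call its relatively open faces \emph{cells}. By Cramer's rule, the normal fan of $Q_b$ is constant on each cell, and the vertices of $Q_b$ depend linearly on $b$ there. On an open cell, $Q_b$ is simple or empty, and
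\begin{equation}\label{eq:vertices}
\cZ_A(b;z)=\sum_{K',J'}|\det A_{K'J'}|\ \frac{\prod_{\kappa\notin K'}x_\kappa}{\prod_{\gamma\notin J'}z_\gamma}.
\end{equation}
The sum runs over the invertible square submatrices, including the empty one, for which the point defined by $x_\kappa=0$ for $\kappa\in K'$ and $z_\gamma=0$ for $\gamma\notin J'$ lies in $Q_b$. By the continuity proved below, \eqref{eq:vertices} determines $\cZ_A$ for every $b$.

\subsection{The pushforward}

Let $\cB\subset\cA^m$ be an open substack. Let $b\colon\RR^m\to\RR^K$ be an integral linear map that sends the relative interior of each cone of $\cB$ into a cell. Let $\xi\in\ZZ^J$ have no zero entry and satisfy $A\xi=0$. Put
\[
\tau_\pm=\min_{\pm\xi_\gamma>0}z_\gamma/|\xi_\gamma|,\qquad x_\kappa^+=\max(x_\kappa,0).
\]
Let $\cW\to\cB\times\cA^J$ be the subdivision into the common domains of linearity of these functions. The intersection of the divisors $E_\pm$ of $\tau_\pm$ lies over $\cB\times B\Gm^J$.

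\begin{proposition}\label{prop:push}
\begin{enumerate}
\item The function $\cZ_A(b;z)\prod_\gamma z_\gamma$ is a polynomial in $z$. Its coefficients are continuous functions of $b$, polynomial on the closure of each cell.
\item As power series in $t^{-1}$, the class
\[
\frac{\prod_\kappa x_\kappa^+}{(t+\tau_+)(-t+\tau_-)}\cap\bigl(E_+\cdot E_-\cdot[\cW]\bigr)
\]
pushes forward to $\cZ_A(b;z+t\xi)\cap[\cB\times B\Gm^J]$.
\end{enumerate}
\end{proposition}

\begin{proof}
The Chow ring of $\cB$ is a Stanley--Reisner ring, so classes are detected on the charts of the cones of $\cB$. We may therefore assume $\cB=\cA^m$, with coordinates $y_1,\dots,y_m$.

Let $\rho^+=\{(y,z): y\ge0,\ z\in Q_{b(y)}\}$. We first show that
\begin{equation}\label{eq:fibration}
y_1\cdots y_m\,\Omega_{\rho^+}(y,z)=\Omega_{Q_{b(y)}}(z).
\end{equation}
Both sides vanish unless $Q_{b(y)}$ is full-dimensional for $y>0$. In that case its vertices $v(y)$ are linear in $y$, with constant normal cones $C_v$. The dual of $\rho^+$ is the union over $v$ of the cones
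\[
\{(\mu,\eta):\eta\in C_v,\ \mu+\eta\circ v\ge0\},
\]
whose interiors are disjoint. Substituting $\mu'=\mu+\eta\circ v$, the integral over the $v$-th cone becomes $(y_1\cdots y_m)^{-1}$ times the $v$-th term of $\Omega_{Q_{b(y)}}(z)$. This proves \eqref{eq:fibration}.

The function $\prod_\kappa x_\kappa^+$ equals $\prod_\kappa x_\kappa$ on $\rho^+$ and vanishes elsewhere. Additivity and \eqref{eq:fibration} give
\begin{equation}\label{eq:sum}
y_1\cdots y_m\sum_\rho\Bigl(\prod_\kappa x_\kappa^+\Bigr)_{\!\rho}\,\Omega_\rho(y,z)=\cZ_A(b(y);z),
\end{equation}
with $\rho$ running over the maximal cones of $\cW$. By \eqref{eq:brion}, the function in (1) is thus the pushforward of $\prod_\kappa x_\kappa^+$. So it is a polynomial, and its formation commutes with restriction to faces. This part of the argument does not involve $\xi$. Applying it to the cones of a smooth fan refining the arrangement proves (1).

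For (2), let $\rho$ be a maximal cone of $\cW$. The exit times are linear on $\rho$, with $\tau_\pm(\xi)=\pm1$. The cone $\rho$ is defined by $\tau_\pm\ge0$ together with inequalities that are invariant under translation by $\xi$.

Let $\rho_0^\vee=\rho^\vee\cap\xi^\perp$. If both exit times are finite, then $\tau_++\tau_-\in\rho_0^\vee$. In all cases, $\rho^\vee$ is the union of the cones $\rho_0^\vee+\RR_{\ge0}\tau_\pm$, and their interiors are disjoint. Hence $\Omega_\rho=\Omega_0\cdot(\tau_+^{-1}+\tau_-^{-1})$, where $\Omega_0$ is invariant under translation by $\xi$. Translation by $t\xi$ replaces $\tau_\pm$ by $\tau_\pm\pm t$, so
\begin{equation}\label{eq:shift}
\Omega_\rho(y,z+t\xi)=\frac{\tau_+\tau_-}{(t+\tau_+)(-t+\tau_-)}\ \Omega_\rho(y,z).
\end{equation}

Write the pushforward in (2) as $Z\cap[\cA^m\times B\Gm^J]$. Its image in $\cA^m\times\cA^J$ is $Z\prod_\gamma z_\gamma$. By \eqref{eq:brion} and \eqref{eq:shift},
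\[
Z=y_1\cdots y_m\sum_\rho\Bigl(\prod_\kappa x_\kappa^+\Bigr)_{\!\rho}\,\Omega_\rho(y,z+t\xi).
\]
Since $A\xi=0$, the $x_\kappa$ are invariant under translation by $\xi$. By \eqref{eq:sum}, this expression is $\cZ_A(b(y);z+t\xi)$.
\end{proof}

\section{Normal crossings targets}\label{sec:snc}

We now prove Proposition~\ref{prop:contribution}. Fix $G$ and $u$, and let $\nu_{h,j}$ be the weight of $f^*\cO(D_j)$ at the flag $h$.

\subsection{The pieces}

\begin{lemma}\label{lem:pieces}
Assume $(\star)$, and let $h$ be a flag of a piece $C_v$.
\begin{enumerate}
\item Either $C_v$ is pointwise fixed, or it is a chain of rational curves, each covering the closure of a one-dimensional orbit. In the second case its flags lie at the two ends.
\item We have $j\in I_v$ if and only if $\nu_{h,j}\notin\QQ\,\omega_h$. For such $j$, the cohomology of $f^*\cO(D_j)$ on $C_v$ has no invariants.
\item If $j\notin I_v$, then $C_v$ meets $f^{-1}D_j$ only at flags.
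\item The weight $w_{v,j}=\nu_{h,j}-u_{h,j}\omega_h$ is independent of $h$. It is nonzero exactly when $j\in I_v$.
\end{enumerate}
\end{lemma}

\begin{proof}
By stability, a component on which $\bT$ acts nontrivially covers the closure of a one-dimensional orbit. At a node of weight zero the two tangent weights are opposite. So either both branches are pointwise fixed, or neither is. A piece of the second kind cannot be a cycle, since the weights of an ample linearized line bundle are strictly monotone along it. This proves (1).

Let $\bT_v$ be the identity component of the kernel of $\omega_h$. It acts trivially on $C_v$, and it acts on $f^*\cO(D_j)|_{C_v}$ through a single character. This character is nontrivial exactly when $\nu_{h,j}\notin\QQ\,\omega_h$. In that case the cohomology has no invariants, so the equation of $D_j$ vanishes on $C_v$.

Suppose instead that the character is trivial. If $C_v$ is pointwise fixed, then $(\star)$ shows that its image misses $D_j$. If $C_v$ is a chain, then $(\star)$ shows that no component maps into $D_j$. The equation of $D_j$ is then a nonzero monomial on each component. If it vanishes to order $d\ge0$ at a fixed point of a branch with tangent weight $\omega$, the line bundle has weight $d\omega$ there. At a node of the chain the tangent weights are opposite, so both orders are zero. An end that is not a flag has order zero as well, by conditions (2) and (3) on the slopes. This proves (2) and (3), and shows that $w_{v,j}=0$ for $j\notin I_v$.

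For $j\in I_v$, part (2) gives $w_{v,j}\neq0$. Independence of $h$ is clear on a pointwise fixed piece. On a chain with flags $h$ and $h'$, we have $\omega_{h'}=-\omega_h$. The difference $\nu_{h,j}-\nu_{h',j}$ is the degree times $\omega_h$, which is $(u_{h,j}+u_{h',j})\,\omega_h$. This proves (4).
\end{proof}

Both classes in Proposition~\ref{prop:contribution} are rational functions on the Lie algebra of $\bT$, with values in $A_*(\Mbar_G)$. It suffices to compare them on a general one-parameter subgroup $T\to\bT$. We choose $T$ to have the same fixed loci as $\bT$, and to keep nonzero each of the finitely many nonzero weights that occur.

Let $\xi\in\ZZ^J$ be the vector of weights of the classes \eqref{eq:subst}. Its entries are $\omega_h+\omega_{h'}$ and $w_{v,j}$, and none is zero. By Lemma~\ref{lem:pieces}(4), the linear part of each form \eqref{eq:x} takes on $\xi$ the value
\begin{equation}\label{eq:Axi}
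(\nu_{h',j}+u_{h,j}\omega_{h'})-(\nu_{h,j}-u_{h,j}\omega_h)-u_{h,j}(\omega_h+\omega_{h'})=0 .
\end{equation}

\subsection{Line bundles on the pieces}

Let $\fS$ be the stack of graded points of $\fM$, together with an identification of their pieces, moving nodes and tangent weights with those of $G$. It is smooth, and \'etale over $\fM^\gr$. We give it the logarithmic structure of the normal crossings divisor along which some piece is singular. We shrink $\fS$ to a quasi-compact neighborhood of the image of $\Mbar_G$.

Let $\fQ\to\fS$ parameterize line bundles $L_{v,j}$ on $C_v$ of degree $\sum_hu_{h,j}$, one for each pair with $j\in I_v$. Each has a unique linearization with weights $\nu_{h,j}$ at the flags. We shrink $\fQ$ to a quasi-compact neighborhood of the image of $\Mbar_G$ on which these bundles have no invariant cohomology. For $j\notin I_v$, put $L_{v,j}=\cO(\sum_hu_{h,j}h)$.

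Finally, let $\fP\to\fQ$ be the $\Gm^K$-torsor of isomorphisms
\[
L_{v,j}|_h\simeq L_{v',j}|_{h'},\qquad (e,j)\in K.
\]

\begin{lemma}\label{lem:P}
The stack $\fP$ is open in $\fS\times_{\fM^\gr}\fM(\uA^k)^\gr$ and contains the image of $\Mbar_G$. Give $q\colon\Mbar_G\to\fP$ and $q_0\colon\Mbar_G\to\fS$ the obstruction theories $(R\pi_*f^*T^{\log}_X)^\fix$ and $(R\pi_*f^*T_{\uX})^\fix$, respectively. Then $q_0^!$ is smooth pullback along $\fP\to\fS$ followed by $q^!$.
\end{lemma}

\begin{proof}
A point of the fiber product is a collection of equivariant line bundles $L_j$ on $C$ with invariant sections $s_j$. We impose the following open conditions:
\begin{itemize}
\item the weights at the flags are the $\nu_{h,j}$;
\item the restrictions $L_j|_{C_v}$ with $j\in I_v$ define a point of $\fQ$;
\item for $j\notin I_v$, the section $s_j|_{C_v}$ has divisor $\sum_hu_{h,j}h$.
\end{itemize}
The last condition is open because the weights already force $s_j$ to vanish along that divisor. All three conditions hold on $\Mbar_G$, by Lemma~\ref{lem:pieces}.

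Under these conditions, $s_j|_{C_v}=0$ for $j\in I_v$. For $j\notin I_v$, the pair $(L_j,s_j)|_{C_v}$ is uniquely isomorphic to $L_{v,j}$ with its canonical section. It remains to glue at the moving nodes.

If $(e,j)\notin K$, then $u_{h,j}$ and $u_{h',j}$ are nonnegative with sum zero. So $s_j$ is nonzero at the node, and it determines the gluing. If $(e,j)\in K$, then the weight at the node is nonzero. So $s_j$ vanishes there on both sides, and the gluing is arbitrary. The open substack is therefore $\fP$.

The tangent complex of the smooth morphism $\fP\to\fS$ is the fixed part of $R\pi_*\bigoplus_j[\cO\to L_j]$, with $L_j$ in degree zero. The tangent triangle of $\uX\to\uA^k$ therefore makes the three obstruction theories a compatible triple, by Lemma~\ref{lem:fixed}.
\end{proof}

\subsection{Double ramification}\label{sec:DR}

Let $\Div\to\fS$ parameterize the functions $\alpha_{v,j}$ of Section~\ref{sec:graphs}, with their prescribed slopes and with minimum zero. We require only that the bundles $\cO(\alpha_{v,j})$ define a point of $\fQ$. The stack $\Div$ is logarithmically \'etale over $\fS$. Its Abel--Jacobi map to the Picard spaces of the pieces is proper \cite{MW}, so $\Div$ is of finite type.

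The values $a_{h,j}$ are global piecewise linear functions on $\Div$. We subdivide $\Div$ along the hyperplanes of Section~\ref{sec:forms}, and then apply the subdivision theorem of \cite{ACMW}. We may thus assume that $\Div$ has a strict, smooth map onto an open substack $\cB\subset\cA^m$ satisfying the hypotheses of Proposition~\ref{prop:push}.

Let $0^!$ be the Gysin map of the zero section in the product of the relative Picard spaces of the pieces. We apply it to the bundles $f^*\cO(D_j)\otimes\cO(-\alpha_{v,j})$ on $\Mbar_G\times_\fS\Div$. The locus where they are fiberwise trivial is $\DR_{G,u}$, and by definition
\[
[\DR_{G,u}]^\vir=0^!\,q_0^![\Div].
\]

Let $\fW_0\subset\fQ\times_\fS\Div$ be the locus where every $L_{v,j}\otimes\cO(-\alpha_{v,j})$ with $j\in I_v$ is fiberwise trivial. It is the product of $\Div$ with one copy of $B\Gm$ for each such pair $(v,j)$, and it is the transverse preimage of the zero section. Since $0^!$ commutes with $q^!$, Lemma~\ref{lem:P} gives
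\begin{equation}\label{eq:DR}
\DR_{G,u}=\Mbar_G\times_\fQ\fW_0,\qquad
[\DR_{G,u}]^\vir=q^![\fW_0\times_\fQ\fP].
\end{equation}

\subsection{Logarithmic lifts}

Let $\fD_0$ be the part of $\fP\times_{\fM(\uA^k)^\gr}\fM(\cA^k)^\gr$ on which the slopes are $u$. It is smooth over $\Log^\gr$. By \eqref{eq:basechange} and \eqref{eq:square},
\[
\Mbar_{G,u}=\Mbar_G\times_\fP\fD_0 .
\]
By Lemma~\ref{lem:fixed}, the virtual pullback from $\Log^\gr$ to $\Mbar_{G,u}$ is smooth pullback to $\fD_0$ followed by $q^!$. Theorem~\ref{thm:main} therefore says that the pullback of $\zeta$ to $\Mbar_{G,u}$ is the pushforward of
\begin{equation}\label{eq:zeta}
\frac1{e(N_G)}\ q^!\left(\frac{[\cR\times_{\Log^\gr}\fD_0]}{(t+\tau_+)(-t+\tau_-)}\right).
\end{equation}

To compute this, we embed $\fD_0$ in a logarithmically smooth stack. Let $\mathbb V\to\fS$ be the total space of $\bigoplus_eT_h\otimes T_{h'}$. We add its coordinate hyperplanes to the logarithmic structure, and call the new generators $\ell_e$. On the zero section, this is the logarithmic structure pulled back from $\fM$.

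Let $\fD\to\mathbb V$ parameterize piecewise linear functions $\phi_{v,j}$ on $C_v$, for $j\in I_v$, with the following properties. They have slopes $u_{h,j}$ along the flags and nonnegative values at the vertices. The bundles $\cO(\phi_{v,j})$ define a point of $\fQ$. Finally,
\begin{equation}\label{eq:glue}
\phi_{v',j}(h')=\phi_{v,j}(h)+u_{h,j}\ell_e\qquad\text{for }(e,j)\in K.
\end{equation}
Here $\phi_{v,j}(h)$ is the value at the vertex carrying $h$, and it is taken to be zero for $j\notin I_v$. The stack $\fD$ is logarithmically \'etale over $\mathbb V$.

Up to saturation, the characteristic monoids of $\fD$ have three kinds of generators. These are the lengths of the edges inside the pieces, the $\ell_e$, and the vertex values of the $\phi_{v,j}$. We give them the weights $0$, $\omega_h+\omega_{h'}$ and $w_{v,j}$, respectively. By \eqref{eq:Axi}, these weights respect the relations wherever no generator of nonzero weight is invertible.

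\begin{lemma}\label{lem:D}
The stack $\fD_0$ is the closed substack of $\fD$ cut out by the monomials of nonzero weight.
\end{lemma}

\begin{proof}
The map $\fM(\cA^k)\to\fM$ is locally a base change of a map of Artin cones, and graded points commute with fiber products. A graded point of $\fM(\cA^k)$ over $\fS$ therefore consists of the functions $\phi_j$, together with weights on the characteristic monoid that extend the given weights of the nodes. All monomials of nonzero weight are required to vanish.

Suppose the point lies over $\fP$. Then $\phi_j$ is zero at the vertices of $C_v$ for $j\notin I_v$. For $j\in I_v$, we have
\[
\cO(\phi_j)|_h=\cO(\phi_j(h))\otimes T_h^{u_{h,j}},
\]
so $\phi_j(h)$ has weight $w_{v,j}$. The other vertex values on $C_v$ have the same weight, since the nodes inside $C_v$ have weight zero. Thus the weights are the ones assigned above.

Finally, giving $\phi_j$ on $C$ is the same as giving its restrictions to the pieces subject to \eqref{eq:glue}. Conversely, such data define a point over $\fP$.
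\end{proof}

By \eqref{eq:min}, the exit times on $\fD_0$ extend to all of $\fD$, as minima of the generators divided by their weights. By Lemma~\ref{lem:D}, the cycle $[\cR\times_{\Log^\gr}\fD_0]$ is $E_+\cdot E_-$ on the corresponding subdivision of $\fD$. By the projection formula, we may compute it on any finer projective subdivision.

\subsection{Proof of Proposition~\ref{prop:contribution}}

Let $\fW$ be the product of $\mathbb V\times_\fS\Div$ with one copy of $\cA$ for each pair $(v,j)$ with $j\in I_v$. Call the coordinates of these copies $\delta_{v,j}$. Setting $L_{v,j}=\cO(\delta_{v,j}+\alpha_{v,j})$ defines a map $\fW\to\fQ$.

There is a strict, smooth map $\fW\to\cB\times\cA^J$, and the preimage of $\cB\times B\Gm^J$ is $\fW_0$. Let $\widetilde\fW\to\fW$ be the pullback of the subdivision $\cW$ of Proposition~\ref{prop:push}. The hypothesis $A\xi=0$ of that proposition is \eqref{eq:Axi}.

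Let $\widetilde\fD\subset\widetilde\fW$ be the open substack on which all the piecewise linear functions $x_{e,j}$ are zero. Setting $\phi_{v,j}=\delta_{v,j}+\alpha_{v,j}$ defines a map $\widetilde\fD\to\fD$. This map is a projective subdivision. Indeed, it first makes each $\phi_{v,j}$ attain a minimum $\delta_{v,j}$ on the vertices, then pulls back our subdivision of $\Div$, and then makes the exit times linear. The exit times of $\fD$ pull back to the functions $\tau_\pm$ of Proposition~\ref{prop:push}. So the class inside $q^!$ in \eqref{eq:zeta} is the pushforward of the restriction to $\widetilde\fD$ of
\[
\Theta=\frac{E_+\cdot E_-\cdot[\widetilde\fW]}{(t+\tau_+)(-t+\tau_-)} .
\]

Next we account for the gluing at the moving nodes. On $\fW$ we have $\cO(\ell_e)=T_h\otimes T_{h'}$. Hence \eqref{eq:x} gives a canonical isomorphism
\[
\operatorname{Hom}(L_{v,j}|_h,\,L_{v',j}|_{h'})=\cO(x_{e,j}).
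\]
Thus $\widetilde\fW\times_\fQ\fP$ is the torsor of trivializations of the bundles $\cO(x_{e,j})$. Over $\widetilde\fD$ these bundles are canonically trivial, which gives a section
\[
s\colon\widetilde\fD\to\widetilde\fW\times_\fQ\fP .
\]
Over $\fD_0$, this trivialization is the gluing of $\cO(\phi_j)$ at the node. So $s$ is compatible with the map $\fD_0\to\fP$.

For $\kappa\in K$, write $x_\kappa=x_\kappa^+-x_\kappa^-$ with $x_\kappa^\pm\ge0$. On the torsor, the tautological trivialization identifies $\cO(x_\kappa^+)$ with $\cO(x_\kappa^-)$. The canonical sections of these two bundles have no common zero. Their difference therefore vanishes exactly where both are nonzero and the tautological trivialization is the canonical one.

It follows that the image of $s$ is closed, and that it is cut out by one section of each $\cO(x_\kappa^+)$. These sections form a regular sequence on every fiber that meets the image. Consequently
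\[
s_*(\Theta|_{\widetilde\fD})=\prod_{\kappa\in K}x_\kappa^+\cap\operatorname{pr}^*\Theta
\]
as classes supported on $(E_+\cap E_-)\times_\fQ\fP$. By Proposition~\ref{prop:push}(2) and flat base change, the pushforward of this class to $\fW_0\times_\fQ\fP$ is
\[
\cZ_A(b;z+t\xi)\cap[\fW_0\times_\fQ\fP].
\]

All the pushforwards used here are along projective morphisms over $\fP$, so they commute with $q^!$. By \eqref{eq:DR}, the pushforward of \eqref{eq:zeta} to $\Mbar_G$ equals that of
\[
\cZ_A(b;z+t\xi)\cap[\DR_{G,u}]^\vir/e(N_G).
\]
Finally, on $\DR_{G,u}$ we have $f^*\cO(D_j)|_{C_v}=\cO(\delta_{v,j}+\alpha_{v,j})$. Restricting to a flag shows that $z+t\xi$ is the substitution \eqref{eq:subst}. \qed

\section{Examples}

\subsection{A smooth divisor}

Let $\Gm$ act nontrivially and fix a smooth divisor $D$ pointwise. A moving node in $D$ joins a chain, meeting $D$ with multiplicity $d_e$, to a pointwise fixed piece $v$. Orienting the edge toward $v$ gives $x_e=\delta_v+a_{h'}-d_e\ell_e$. Formula \eqref{eq:vertices} then yields
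\[
\cZ_{G,u}=\prod_{e\notin D}\frac1{\ell_e}\ \prod_{v\subset D}\frac1{\delta_v}\ \prod_{e\in D}\Bigl(d_e+\frac{x_e}{\ell_e}\Bigr).
\]
The substitution \eqref{eq:subst} sends each $x_e$ to zero. What remains are the ordinary node factors, the multiplicities $d_e$, and the rubber denominators of \cite{GV}, with one denominator for each connected piece in $D$.

\subsection{Finitely many orbits}\label{sec:GKM}

Suppose that $\uX$ has finitely many orbits of dimension at most one. Then the tangent weights at each fixed point are pairwise independent, and $(\star)$ holds. Each piece is either contracted to a fixed point, or is a single totally ramified cover of an invariant curve, of degree $d_v$.

The stack $\Mbar_G$ is smooth, and its virtual class is its fundamental class. The product of the spaces $\Mbar_{g_v,n_v}$ over the contracted pieces covers it with degree $\prod_v d_v$ \cite{GP,LS}. On this product, $[\DR_{G,u}]^\vir$ is the product in logarithmic Chow theory of the classes
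\[
\operatorname{logDR}_{g_v}\bigl((u_{h,j})_h\bigr),\qquad v\text{ contracted},\ j\in I_v;
\]
see \cite{HS}. A formula for these classes is given in \cite{HMPPS}.

For a contracted piece or a moving node, let $W$ denote the set of tangent weights of the smallest stratum of $X$ through its image. Write $\Lambda_g(\mu)=\mu^g-\lambda_1\mu^{g-1}+\dots+(-1)^g\lambda_g$. The normalization sequence gives
\[
\frac1{e(N_G)}=\prod_{v\text{ contracted}}\ \prod_{\mu\in W(v)}\frac{\Lambda_{g_v}(\mu)}\mu\ \cdot\ \prod_e\prod_{\mu\in W(e)}\mu\ \cdot\prod_{v\text{ cover}}\frac{\prod_p\omega_p}{e\bigl(R\Gamma(C_v,f^*T_X^{\log})^\mov\bigr)},
\]
where $p$ runs over the ends of the cover that are not flags.

The slopes that occur are bounded explicitly. Summing the balancing condition over the vertices below a given level of $\phi_j$ gives
\[
|u_{h,j}|\le\sum_v\max\bigl(0,\,D_j\cdot f_*[C_v]\bigr).
\]
Together with \eqref{eq:vertices}, these formulas make Theorem~\ref{thm:snc} a finite algorithm.

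\begin{corollary}
Suppose $\uX$ has finitely many orbits of dimension at most one, and $2g-2+n>0$. Then the logarithmic Gromov--Witten cycles of $X$, with descendants and with Chow insertions from the evaluation strata, are tautological in $A_*(\Mbar_{g,n})$.
\end{corollary}

\begin{proof}
The insertions lift to equivariant classes, and these restrict to scalars at the fixed points. By \cite{HMPPS}, each term of the formula is a polynomial in tautological classes and piecewise polynomials, on a subdivision of $\prod_v\Mbar_{g_v,n_v}$. Piecewise polynomials push forward to tautological classes \cite{MPS}. The equivariant cycle on $\Mbar_{g,n}$ thus has tautological coefficients, and so does its nonequivariant limit.
\end{proof}

For toric pairs this was proved by Maulik and Ranganathan \cite{MR} using degenerations. The corollary also covers wonderful compactifications of adjoint groups, which have finitely many invariant curves \cite{Brion2}.

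\subsection{Conics tangent to a line}

We finish with a numerical check that includes a singular point. Let $\uX=\PP^2$ and let $D$ be a line. Take $g=0$ and degree two, with one marking of contact order two.

Let $x$ and $x'$ be the fixed points on $D$, and let $L$ and $L'$ be the other invariant lines through them. Let $r$ and $r+s$ be the tangent weights at $x$ along $D$ and $L$. Seven graphs have the marking at $x$. Their terms in Theorem~\ref{thm:snc} are as follows.

\[
\renewcommand{\arraystretch}{1.35}
\begin{array}{l|c|c}
\text{fixed map}&\text{contribution}&\psi\\\hline
\text{double cover of }L&1/\bigl(rs(r+s)(r-s)\bigr)&-(r+s)/2\\
\text{double cover of }D&-1/(r^3s)&-r/2\\
\text{contracted piece joined to }L,\,L&1/\bigl(2rs^2(r+s)\bigr)&0\\
\text{contracted piece joined to }L,\,D&-1/(r^2s^2)&0\\
\text{contracted piece joined to }D,\,D&(r+s)/(2r^3s^2)&0\\
D\text{ joined at }x'\text{ to }L'&1/\bigl(r^2(r+s)(s-r)\bigr)&-r\\
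D\text{ joined at }x'\text{ to }D&1/\bigl(2r^3(r+s)\bigr)&-r
\end{array}
\]

In the fifth row the tropical equations are $\delta=\delta_1+\ell_1=\delta_2+\ell_2$. They define the cone over a square, and
\[
\cZ_{G,u}=\frac{\delta}{\delta_1\delta_2\ell_1\ell_2}=\frac{r+s}{r^2s^2}.
\]

The seven contributions sum to zero, as they must, since the moduli space has dimension four. Multiplying them by $r\psi^3$ and summing gives
\[
\int_{[\Mbar_\Gamma(X)]^\vir}\operatorname{ev}^*[\mathrm{pt}]\ \psi^3=\frac18 .
\]
This agrees with Gathmann's formula \cite{Gathmann}, which identifies the integral with the descendant invariant $\langle[\mathrm{pt}]\,\psi^4\rangle_{0,2}=1/(2!)^3$ of $\PP^2$.

\end{document}
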